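\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\nb}{n_{\rm b}}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\De}{\Delta}
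\newcommand{\jx}{\langle x\rangle}
\newcommand{\jxi}{\langle \xi\rangle}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title[The Euler-Maxwell System in a Non-uniform Background]{GLOBAL SMOOTH FLOWS FOR THE EULER-MAXWELL SYSTEM IN A NON-UNIFORM ION BACKGROUND: NON-RELAXATION CASE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional Euler-Maxwell system for electrons is considered without any dissipation, in a fixed ion background of variable density. Steady states of arbitrarily large amplitude are shown to be asymptotically stable: small irrotational perturbations stay smooth for all time and scatter. For isothermal electrons this holds for every smooth localized excess of ions, with no smallness, symmetry or spectral assumption. For general profiles and pressures it holds if sound rays are not trapped, the threshold frequency is regular, and the trapped plasma oscillations, if any, satisfy the Fermi golden rule.
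\end{abstract}

\maketitle

Keywords: Euler-Maxwell system; non-constant steady state; global existence; radiation damping.

\section{Introduction}

An electron fluid which moves through fixed ions and interacts with its own electromagnetic field obeys the Euler-Maxwell system
\begin{equation}\label{EM}
\left\{\begin{array}{l}
\pa_t n+\na\cdot(nu)=0,\\[1mm]
\pa_t u+u\cdot\na u+\frac1n\na p(n)=-(E+u\times B)-\nu u,\\[1mm]
\pa_t E-\na\times B=nu,\qquad \pa_t B+\na\times E=0,\\[1mm]
\na\cdot E=\nb(x)-n,\qquad \na\cdot B=0,
\end{array}\right.
\end{equation}
for $t>0$, $x\in\R^3$. The unknowns are the density $n$, the velocity $u$ and the fields $E,B$. The pressure is any smooth function with $p'>0$, and we write
\[
c(n)=\sqrt{p'(n)},\qquad c_0=c(1),\qquad h(n)=\int_1^n\frac{p'(s)}{s}\,ds .
\]
The ion density, or doping profile, satisfies $\nb>0$ and $\nb-1\in\CS$, where $\CS$ is the Schwartz class. It determines a steady state $[n_*,0,E_*,0]$ through
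\begin{equation}\label{steady}
-\De h(n_*)+n_*=\nb,\qquad E_*=-\na h(n_*).
\end{equation}
Throughout this paper the relaxation frequency is $\nu=0$. The initial data $[n_0,u_0,E_0,B_0]$ are required to satisfy
\begin{equation}\label{cc}
\na\cdot E_0=\nb-n_0,\qquad B_0=\na\times u_0 .
\end{equation}
The second condition is the usual irrotationality condition. It removes a transported mode which does not decay when $\nu=0$.

For $\nu>0$ and $\nb=1$, global smooth solutions near the constant state and their decay rates were obtained by Duan \cite{Du}, who pointed to $\nu=0$ as the next and harder case; see also \cite{UWK}. Still with $\nu>0$, non-constant steady states were shown to be stable by Liu-Zhu \cite{LZ} in $\R^3$ for nearly constant $\nb$, and by Peng \cite{Pe} on the torus for general $\nb$. These proofs rest on the dissipation. For $\nu=0$, shocks have to be prevented by dispersion, as Guo \cite{Guo} discovered for the Euler-Poisson system. Germain-Masmoudi \cite{GM} proved global existence for \eqref{EM} with $\nb=1$ for generic sound speeds, and Ionescu-Pausader \cite{IP} did so for all sound speeds. The two-fluid model, the planar problem and the lifespan of flows with vorticity were treated in \cite{GIP}, \cite{DIP} and \cite{IL}, respectively.

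All these results for $\nu=0$ concern a constant state. Those on the Euler-Maxwell system analyze the resonances between plane waves, and so depend on translation invariance. To our knowledge, no non-constant steady state of \eqref{EM} with $\nu=0$ has been shown to be globally stable, even a nearly constant one. We prove this for states of any amplitude.

Let $\Omega_1,\Omega_2,\Omega_3$ be the generators of rotations. If $a$ is the $j$-th coordinate vector, then $\Omega_jf=(a\times x)\cdot\na f$ for scalars and $\Omega_jv=(a\times x)\cdot\na v-a\times v$ for vectors. Let $Z^\al$ denote a product of $|\al|$ of the operators $\pa_j,\Omega_j$, and set
\[
\|U\|_{Z^N}=\sum_{|\al|\le N}\|Z^\al U\|_{L^2},\qquad U=[n-n_*,u,E-E_*,B].
\]
Let $e^{tL_0}$ be the flow of the system linearized at the constant state with $\nb=1$.

\begin{theorem}\label{thm1}
Let $\nu=0$, $N\ge20$, and let one of the following hold:
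\begin{itemize}
\item[(a)] $p(n)=An$ with $A>0$, and $\nb\ge1$;
\item[(b)] $p''\ge0$, and $\nb$ is a non-increasing function of $|x|$;
\item[(c)] $\sup_x(1+|x|^2)|\nb(x)-1|$ is small, depending on $p$.
\end{itemize}
There are $\delta_0,C_0>0$, depending on $p,\nb,N$, such that if \eqref{cc} holds and
\[
\eps:=\|U(0)\|_{Z^N}\le\delta_0,
\]
then \eqref{EM} has a unique global solution with $U\in C([0,\infty);H^N)$, and
\begin{gather}
\sup_{t\ge0}\|U(t)\|_{Z^N}\le C_0\eps,\label{t.1}\\
\int_0^\infty\|(1+|x|)^{3/4}U(t)\|_{L^\infty}^3\,dt\le C_0\eps^3.\label{t.2}
\end{gather}
Moreover, there is $U_+\in H^{N-1}$ such that, as $t\to\infty$,
\begin{equation}\label{t.3}
\|U(t)-e^{tL_0}U_+\|_{H^{N-1}}\to0,\qquad \|U(t)\|_{L^q}\to0\quad(2<q\le\infty).
\end{equation}
\end{theorem}

In (a) and (b) the size of $\nb-1$ is unrestricted, and in (a) so is its shape. Case (b) contains all power laws $p=An^\ga$ with $\ga\ge1$. The perturbation is never assumed to be symmetric.

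A deficit of ions can trap linear plasma oscillations, which then do not decay. The general result allows for them.

\begin{theorem}\label{thm2}
Let $\nu=0$, $N\ge20$, and assume the following conditions, which are stated precisely in Section \ref{sec.ref}:
\begin{itemize}
\item[(H1)] no sound ray of the steady state is trapped;
\item[(H2)] the threshold frequencies $\pm1$ are regular;
\item[(H3)] every trapped linear oscillation radiates at second order.
\end{itemize}
Then the conclusions of Theorem \ref{thm1} hold with \eqref{t.2} replaced by
\begin{equation}\label{t.4}
\int_0^\infty\|U(t)\|_{L^\infty}^4\,dt\le C_0\eps^2 .
\end{equation}
If there are no trapped oscillations, \eqref{t.2} holds as well.
\end{theorem}

Condition (H3) is the Fermi golden rule, which is also assumed in the works of Soffer-Weinstein \cite{SW} and Bambusi-Cuccagna \cite{BC} on radiation damping. The closest result of that kind is due to L\'eger-Pusateri \cite{LP}, who treat a semilinear quadratic Klein-Gordon equation with one trapped mode. Here the system is quasilinear, has two speeds and a variable principal part, and may have any number of modes. We do not verify (H3) for a profile which has trapped modes; in Theorem \ref{thm1} we prove that there are none. Unlike \cite{IP,LP}, we obtain decay in integrated form and not at a pointwise rate in time.

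The proof uses neither resonance analysis nor normal forms. At the highest order we control only the energy and the local energy, with a weight $|x|^{-1/2-0}$. At lower order, the curvature of the dispersion relation gives a bound such as \eqref{t.2}. Since $3/4>2/3$, these two bounds make the cubic terms in the energy estimate absolutely integrable in space-time. Neither bound needs translation invariance.

Several ideas are borrowed. The pairing of local energy decay with rotations is due to Keel-Smith-Sogge \cite{KSS} and, in the quasilinear form, Metcalfe-Sogge \cite{MS}. The gain from angular regularity is that of Sterbenz \cite{St}; Guo-Nakanishi \cite{GN} used the corresponding radial gain for quadratic interactions. We pass from local decay to dispersive bounds as in Rodnianski-Schlag \cite{RS}, absorb large lower-order terms by the exponential weight of Doi \cite{Doi}, and follow Agmon \cite{Ag} for the limiting absorption principle.

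We fix some notation. We write $a\lesssim b$ for $a\le Cb$, where $C$ may depend on $p,\nb,N$ but not on the time interval. The $L^2$ norm is $\|\cdot\|$, $\jx=(1+|x|^2)^{1/2}$, $\|f\|_{H^k_s}=\|\jx^sf\|_{H^k}$ and $L^2_s=H^0_s$. Mixed norms such as $L^pL^2_s$ are taken over $[0,T]\times\R^3$. The function $\chi$, on $\R$ or $\R^3$, is a smooth radial cutoff with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. An \emph{operator of order $k$} is a time-independent pseudodifferential operator with symbol in $S^k_{1,0}$; it maps $H^k_s$ to $L^2_s$ for all $s$. It is \emph{localized} if its symbol, multiplied by any power of $\jx$, stays in $S^k_{1,0}$; it then maps $H^k_{-2}$ to $L^2_2$. A \emph{Mikhlin multiplier} is a Fourier multiplier with $|\pa^\be m(\xi)|\lesssim|\xi|^{-|\be|}$. It is bounded on $L^2_s$ for $|s|<3/2$, because $\jx^{2s}$ is then an $A_2$ weight \cite[Chapter V]{Stein}.

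Section \ref{sec.ref} reformulates the problem and states four propositions on the linearized system. Section \ref{sec.gl} derives global existence from them, and Section \ref{sec.lin} proves them. The large-time behavior is obtained in Section \ref{sec.dec}.

\section{Reformulation of the problem}\label{sec.ref}

\begin{lemma}\label{lem.st}
Equation \eqref{steady} has a unique positive solution with $n_*-1\in\CS$, and $\inf\nb\le n_*\le\sup\nb$.
\end{lemma}

\begin{proof}
Extend $g=h^{-1}-1$ from $h([\inf\nb,\sup\nb])$ to a smooth function on $\R$ with $0<a_0\le g'\le a_1$. The equation $-\De\phi+g(\phi)=\nb-1$ has a unique $H^1$ solution, the minimizer of a strictly convex coercive functional. It is smooth and vanishes at infinity. The maximum principle gives $\inf\nb\le1+g(\phi)\le\sup\nb$ and
\begin{equation}\label{phi}
|\phi|\le(a_0-\De)^{-1}|\nb-1| .
\end{equation}
By interior estimates $\phi\in\CS$. Take $n_*=1+g(\phi)$. Any other solution obeys the same bounds and so coincides with this one.
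\end{proof}

The field $B-\na\times u$ solves $\pa_tf=\na\times(u\times f)$, so it vanishes for all time by \eqref{cc}. Hence $u\cdot\na u+u\times B=\na|u|^2/2$. For a scalar $q$ and a vector $j$, let
\[
J(q,j)=[-\na\cdot j,\,-\na q,\,j,\,0].
\]
Then $U=[\rho,u,\ee,B]$, with $\rho=n-n_*$ and $\ee=E-E_*$, satisfies
\begin{equation}\label{eqU}
\pa_tU=LU+\CN(U),
\end{equation}
where
\begin{align*}
L_0U&=[-\na\cdot u,\ -c_0^2\na\rho-\ee,\ \na\times B+u,\ -\na\times\ee],\\
LU&=L_0U+J\big((h'(n_*)-c_0^2)\rho,\ (n_*-1)u\big),\\
\CN(U)&=J\big(\tfrac12|u|^2+r,\ \rho u\big),\qquad r=h(n_*+\rho)-h(n_*)-h'(n_*)\rho .
\end{align*}
Let $\CN_2$ be the symmetric bilinear map with $\CN_2(U,U)=J(\frac12|u|^2+\frac12h''(n_*)\rho^2,\rho u)$.

Call $V=[\si,v,\ee,b]$ \emph{compatible} if $\si=-\na\cdot\ee$ and $b=\na\times v$. The fields $U$ and $J(q,j)$ are compatible. The $Z^\al$ preserve compatibility, commute with $L_0$, $J$ and radial Fourier multipliers, and obey the Leibniz rule. Let $\CH$ be the space of complex compatible fields in $L^2$, with the inner product $(\cdot,\cdot)_*$ given by
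\[
(V,V)_*=\int_{\R^3}\big(h'(n_*)|\si|^2+n_*|v|^2+|\ee|^2+|b|^2\big)dx .
\]
The operator $L$ is skew-adjoint on $\CH$. With $\mathbb Q=\na\De^{-1}\na\cdot$, put
\[
\Pi_1V=[\si,\mathbb Qv,\mathbb Q\ee,0],\quad \Pi_2=I-\Pi_1,\quad
\La_1=(1-c_0^2\De)^{1/2},\quad \La_2=(1-\De)^{1/2}.
\]
On compatible fields the $\Pi_j$ commute with $L_0$, and $L_0^2\Pi_j=-\La_j^2\Pi_j$. They select the acoustic and the electromagnetic waves. With $c_*=c(n_*)$, the first two hypotheses read as follows.

\medskip
\noindent(H1) Along every integral curve of the Hamiltonian $c_*(x)|\xi|$, $\xi\ne0$, one has $|x(t)|\to\infty$ as $t\to\infty$.

\smallskip
\noindent(H2) If $V$ is smooth and compatible, $LV=\pm iV$, and $\jx|V|+\jx^2|\na V|$ is bounded, then $V=0$.
\medskip

A \emph{trapped mode} is a nonzero $\varphi\in\CH$ with $L\varphi=-i\om\varphi$ and $|\om|<1$. By Proposition \ref{p.L} below, under (H2) their span has a finite orthonormal basis $\varphi_j,\bar\varphi_j\in\CS$, $1\le j\le\ell$, with $L\varphi_j=-i\om_j\varphi_j$ and $0<\om_j<1$. Let $P_d$ be the orthogonal projection onto this span, and $P_c=I-P_d$. For $F\in\CH\cap\CS$, $\tau,\mu\in\R$ and $z\in\C^\ell$, set
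\[
\Gamma_\tau(F)=\lim_{\eta\downarrow0}\re\big((\eta-i\tau-L)^{-1}P_cF,F\big)_*,\qquad
G_\mu(z)=\sum_{\om_j+\om_k=\mu}z_jz_k\,\CN_2(\varphi_j,\varphi_k).
\]
By the same proposition, $\Gamma_\tau$ is a non-negative Hermitian form which is continuous in $\tau$. By Stone's formula, $\pi^{-1}\Gamma_\tau(F)\,d\tau$ is the spectral measure of $iL$ at $P_cF$. The last hypothesis, which is void if $\ell=0$, is

\medskip
\noindent(H3) $\sum_{\mu>1}\Gamma_\mu(G_\mu(z))>0$ for all $z\in\C^\ell\setminus\{0\}$.
\medskip

We now define the function spaces. Let $\la$ range over $\{1,\frac12,\frac14,\dots\}$. Put $P_\la=\chi(D/\la)-\chi(2D/\la)$ for $\la<1$, and $P_1=1-\chi(2D)$. Thus $P_1$ contains all high frequencies. Fix $s_1=0.51$, $s_2=1.01$, and set
\begin{align*}
\|f\|_{X_\la}&=\|f\|_{L^\infty L^2}+\sum_{i=1,2}\la^{1-s_i}\|f\|_{L^2L^2_{-s_i}},\\
\|F\|_{X'_\la}&=\inf_{F=F_0+F_1+F_2}\Big(\|F_0\|_{L^1L^2}+\sum_{i=1,2}\la^{s_i-1}\|F_i\|_{L^2L^2_{s_i}}\Big),\\
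\|f\|_{Y_\la}&=\sum_{a\in\{3/4,\,7/8\}}\la^{a-5/6}\|\jx^af\|_{L^3L^\infty},
\end{align*}
and
\begin{gather*}
\|f\|_X=\|f\|_{L^\infty L^2}+\sup_\la\|P_\la f\|_{X_\la},\\
\|F\|_{X'}=\sum_\la\|P_\la F\|_{X'_\la},\qquad \|f\|_Y=\sup_\la\|P_\la f\|_{Y_\la}.
\end{gather*}
The dual of $X'_\la$ is $X_\la$, and Mikhlin multipliers are bounded on both, uniformly in $\la$. Operators of order $0$ are bounded on $X_1$ and $X_1'$. Summation in $\la$ gives
\begin{equation}\label{emb}
\begin{aligned}
&\|f\|_{L^2L^2_{-2}}+\|\jD^{-1}\na f\|_{X_1}\lesssim\|f\|_X,\\
&\|F\|_{X'}\lesssim\|F\|_{L^2L^2_2},\qquad \|\jx^{3/4}f\|_{L^3L^\infty}\lesssim\|f\|_Y .
\end{aligned}
\end{equation}

\begin{proposition}\label{p.0}
If $V$ and $F$ are compatible and $\pa_tV=L_0V+F$, then
\begin{align}
\|V\|_X&\lesssim\|V(0)\|+\|F\|_{X'},\label{flatX}\\
\|V\|_Y&\lesssim\sum_{|\be|\le5}\big(\|Z^\be V(0)\|+\|Z^\be F\|_{X'}\big).\label{flatY}
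\end{align}
\end{proposition}

\begin{proposition}\label{p.L}
Assume {\rm(H2)}. The trapped modes belong to $\CS$, have nonzero frequencies, and span a finite-dimensional space. For $F\in\CH\cap L^2_2$, the map $\zeta\mapsto(\zeta-L)^{-1}P_cF\in L^2_{-2}$ extends continuously from $\re\zeta>0$ to $\re\zeta\ge0$. Moreover, let $\chi_\eta=\chi(i\eta L)$ for $0<\eta\le1$. Then
\begin{equation}\label{hi}
\|(1-\chi_\eta)V\|_{L^2_{-2}}\lesssim\eta\|V\|_{H^1_{-2}}\qquad(V\in\CH\cap H^1),
\end{equation}
and the solution of $\pa_tV=LV+P_cF$, $V(0)=P_cV_0$, with $F,V_0$ compatible, satisfies
\begin{equation}\label{lo}
\|\chi_\eta V\|_{L^\infty L^2}+\|\chi_\eta V\|_{L^2L^2_{-2}}\le C_\eta\big(\|V_0\|_{H^1}+\|F\|_{X'}+\|\na F\|_{X'}\big).
\end{equation}
\end{proposition}

\begin{proposition}\label{p.esc}
Assume {\rm(H1)} and let $a(x,\xi)=c_*(x)\La_1(\xi)/c_0$. There is a real symbol $m$ with $|\pa_x^\be\pa_\xi^\ga m|\lesssim\jx^{-|\be|}\jxi^{-|\ga|}$ such that
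\[
\{a,m\}:=\na_\xi a\cdot\na_xm-\na_xa\cdot\na_\xi m\ge\jx^{-2s_1}(1-C\jxi^{-1}).
\]
\end{proposition}

\begin{proposition}\label{p.ver}
In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)}, conditions {\rm(H1)} and {\rm(H2)} hold and there are no trapped modes.
\end{proposition}

By Proposition \ref{p.ver}, Theorem \ref{thm1} is a consequence of Theorem \ref{thm2}.

\section{Global solutions for the nonlinear system}\label{sec.gl}

Assume (H1)--(H3). Let $U$ be a smooth, compactly supported solution of \eqref{eqU} on $[0,T]$. Write $z_j=(U,\varphi_j)_*$ and
\[
U=U_d+W,\qquad U_d=P_dU=\sum_j(z_j\varphi_j+\bar z_j\bar\varphi_j),\qquad W=P_cU .
\]
Components of $U_d$ and $W$ carry the subscripts $d$ and $c$. We have
\begin{equation}\label{eqW}
\pa_tW=LW+P_c\CN(U),\qquad \dot z_j+i\om_jz_j=(\CN(U),\varphi_j)_* .
\end{equation}
Define
\begin{gather*}
\CX=\sum_{|\al|\le N}\|Z^\al W\|_X,\qquad \CX_-=\sum_{|\al|\le N}\|\jD^{-1}Z^\al W\|_X,\\
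\CY=\sum_{|\al|\le N-8}\|Z^\al W\|_Y,\qquad \CM=\CX+\CY+\|z\|_{L^\infty}+\|z\|_{L^4}^2 .
\end{gather*}
We suppose that $\CM\le\CM_0$, where $\CM_0\le1$ is so small that $|\rho|\le\frac12\inf n_*$.

\subsection{Estimates on nonlinear terms}

\begin{lemma}\label{lem.prod}
Let $\la_{\max}$ and $\la_{\min}$ be the largest and smallest of $\la_1,\la_2,\la_3$. Then
\[
\|P_{\la_2}(P_{\la_1}f\,P_{\la_3}g)\|_{X'_{\la_2}}\lesssim\la_{\max}^{-2/3}\la_{\min}^{1/300}\|P_{\la_1}f\|_{X_{\la_1}}\|P_{\la_3}g\|_{Y_{\la_3}},
\]
and the left side vanishes unless the two largest $\la_i$ are comparable.
\end{lemma}

\begin{proof}
The last claim follows from the Fourier supports. By duality it remains to bound $I=\iint|f_1f_2f_3|\,dxdt$ for $f_1,f_2,f_3$ in the unit balls of $X_{\la_1},X_{\la_2},Y_{\la_3}$. By H\"older's inequality, for $i=1,2$,
\begin{equation}\label{interp}
\|f_i\|_{L^2L^2_{-s_1}}\le\la_i^{-1/2},\quad\|f_i\|_{L^3L^2_{-2s_1/3}}\le\la_i^{-1/3},\quad\|f_i\|_{L^6L^2_{-s_2/3}}\le\la_i^{1/300}.
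\end{equation}
Suppose that $\la_3$ is the smallest. We use the second bound twice, together with $\|\jx^{3/4}f_3\|_{L^3L^\infty}\le\la_3^{1/12}$. Since $4s_1/3<3/4$, we get $I\lesssim\la_{\max}^{-2/3}\la_3^{1/12}$. Otherwise, by symmetry, let $\la_2$ be the smallest. We use the first bound for $f_1$, the third for $f_2$, and $\|\jx^{7/8}f_3\|_{L^3L^\infty}\le\la_3^{-1/24}$. Since $s_1+s_2/3<7/8$, we get $I\lesssim\la_{\max}^{-13/24}\la_2^{1/300}$.
\end{proof}

The bound in Lemma \ref{lem.prod} becomes summable over all triples once it is multiplied by any one of $\la_1,\la_2,\la_3$. The Gauss law $\rho_c=-\na\cdot\ee_c$ supplies such a factor. Indeed, for $|\be|\le N$ and $|\ga|\le N-8$,
\begin{equation}\label{gauss}
\|P_\la Z^\be\rho_c\|_{X_\la}+\|P_\la Z^\ga\rho_c\|_{Y_\la}\lesssim\la\CM,\qquad\|Z^\be\rho_c\|_{X_1}\lesssim\CM .
\end{equation}
For the $Y_\la$ norm we used that $\la^3|k(\la\,\cdot)|*\jx^{-a}\lesssim\jx^{-a}$ for $k\in\CS$ and $0\le a<3$. The last bound in \eqref{gauss} follows from the first by summation.

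With $\be,\ga$ in the same range, we shall meet terms of four types:
\begin{itemize}
\item[I.] products of a component of $Z^\be W$ and a component of $Z^\ga W$;
\item[II.] functions bounded by $C|Z^\be\rho_c||Z^\ga\rho_c|$;
\item[III.] functions bounded by $C\CM\jx^{-4}(|Z^\be W|+|z|^2)$;
\item[IV.] functions bounded by $C\jx^{-4}|z|^2$.
\end{itemize}
They satisfy
\begin{equation}\label{types}
\begin{aligned}
\textstyle\sum_\la\la\|P_\la F\|_{X'_\la}&\lesssim\CM^2&&\text{for I and II},\\
\|F\|_{X'}&\lesssim\CM^2&&\text{for III, and for I if one factor comes from $\rho_c$},\\
\|F\|_{X'}&\lesssim\|z\|_{L^4}^2&&\text{for IV}.
\end{aligned}
\end{equation}
For type I this is Lemma \ref{lem.prod} with \eqref{gauss}. For types III and IV it is \eqref{emb}. For type II, \eqref{gauss}, \eqref{interp} and \eqref{emb} give $\|F\|_{L^{3/2}L^2_{2s_1/3}}\lesssim\CM^2$, and the dual of the second bound in \eqref{interp} then gives $\|P_\la F\|_{X'_\la}\lesssim\la^{-1/3}\CM^2$.

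\begin{lemma}\label{lem.N}
Let $F_d=\CN_2(U_d,U_d)$. Then
\[
\sum_{|\al|\le N}\|\jD^{-1}Z^\al(\CN(U)-F_d)\|_{X'}+\sum_{|\al|\le N-1}\|Z^\al(\CN(U)-F_d)\|_{X'}\lesssim\CM^2 .
\]
\end{lemma}

\begin{proof}
Write $\CN(U)-F_d=J(q,j)$. Then $Z^\al j=Z^\al(\rho u-\rho_du_d)$ is covered by the second line of \eqref{types}. Next, $r=\frac12h''(n_*)\rho^2+\rho^3k(n_*,\rho)$ with $k$ smooth. So $Z^\al r$ is a sum of bounded functions times products of at least two factors $Z^\be\rho_c$ or $Z^\be\rho_d$. All factors, except possibly the highest one in $\rho_c$, are $O(\CM)$ in $L^\infty$. It follows that $Z^\al q$ is a sum of terms of types I--III. Since $\jD^{-1}\na$ gains a factor $\la$ at frequency $\la$, \eqref{types} bounds the first sum. The second sum is bounded by the first, as $1=\jD^{-2}-\sum_k(\jD^{-1}\pa_k)^2$.
\end{proof}

Call $g(t,x)$ a \emph{small coefficient} if $|g|\lesssim\CM$ and $g=g_1+g_2$ with
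\[
\|\jx^{3/4}g_1\|_{L^3W^{1,\infty}}+\|\jx^2g_2\|_{L^\infty W^{1,\infty}}\lesssim\CM .
\]
Examples are $u$, $\na u$, and $k(n)-k(n_*)$ for smooth $k$. In the last case take $g_2=k(n_*+\rho_d)-k(n_*)$.

\begin{lemma}\label{lem.com}
Let $g$ be a small coefficient and let $Q_k$ be scalar operators of order $k$. Multiplication by $g$ and the operators $[Q_1,g]$, $[Q_0,g]Q_1$, $[Q_0,gQ_1]$, $Q_{-1}gQ_1$ all map $X_1$ to $X'_1$ with norm $O(\CM)$.
\end{lemma}

\begin{proof}
The theorem of Coifman-Meyer \cite{CM} states that $\|[Q_1,k]f\|\lesssim\|k\|_{W^{1,\infty}}\|f\|$. Conjugating $Q_1$ by $\jx^s$, we obtain the same bound on $L^2_s$. Since $[Q_1,k\jx^{-a}]=[Q_1,k]\jx^{-a}+k[Q_1,\jx^{-a}]$, it follows that
\[
\|[Q_1,g_i]f\|_{L^2_{s+a}}\lesssim\|\jx^ag_i\|_{W^{1,\infty}}\|f\|_{L^2_s}.
\]
Thus $g_1$ and $[Q_1,g_1]$ map $L^3L^2_{-2s_1/3}$ to $L^{3/2}L^2_{2s_1/3}$, while $g_2$ and $[Q_1,g_2]$ map $L^2L^2_{-s_1}$ to $L^2L^2_{s_1}$. By \eqref{interp} this proves the first two claims. The others follow from
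\begin{gather*}
[Q_0,g]Q_1=[Q_0Q_1,g]-Q_0[Q_1,g],\qquad [Q_0,gQ_1]=[Q_0,g]Q_1+g[Q_0,Q_1],\\
Q_{-1}gQ_1=Q_{-1}Q_1g-Q_{-1}[Q_1,g].\qedhere
\end{gather*}
\end{proof}

\subsection{A priori estimates}

\begin{theorem}\label{thm.ap}
If $\CM\le\CM_0$, then $\CM\lesssim\eps_1:=\eps+\CM^2$.
\end{theorem}

\begin{proof}
We estimate the parts of $\CM$ in turn.

\medskip\noindent{\it Step 1.} We claim that
\begin{equation}\label{s1}
\|W\|_{L^\infty L^2}+\|z\|_{L^\infty}\lesssim\eps,\qquad
\|(\CN(U),\varphi_j)_*\|_{L^2(0,T)}\lesssim\|z\|_{L^4}^2+\CM^2 .
\end{equation}
If $H'=h$, the energy
\[
\int\Big(\tfrac12n|u|^2+H(n)-H(n_*)-h(n_*)\rho+\tfrac12|\ee|^2+\tfrac12|B|^2\Big)dx
\]
is conserved and is comparable to $\|U\|^2$. This gives the first bound. An integration by parts gives $|(\CN(U),\varphi_j)_*|\lesssim|z|^2+\CM\|W\|_{L^2_{-2}}$, and hence the second.

\medskip\noindent{\it Step 2.} We claim that
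\begin{equation}\label{s2}
\|z\|_{L^4}^2\lesssim\eps_1 .
\end{equation}
The reason is that the trapped modes cannot radiate more energy than is present. Apply \eqref{lo}, with $\eta=1/3$ and $F=\CN(U)-F_d$, to $W(t)-\int_0^te^{(t-t')L}P_cF_d\,dt'$. By Lemma \ref{lem.N} and \eqref{s1}, $\|\chi_\eta\int_0^Te^{-tL}P_cF_d\,dt\|\lesssim\eps_1$. Now $F_d$ takes values in a fixed finite-dimensional subspace of $\CH\cap\CS$, whose norm we denote by $|\cdot|$. With $\widetilde F(\tau)=\int_0^Te^{it\tau}F(t)\,dt$, the spectral theorem gives
\begin{equation}\label{s2.1}
\int_1^3\Gamma_\tau(\widetilde F_d(\tau))\,d\tau\lesssim\eps_1^2 .
\end{equation}

Write $F_d=\sum_\mu F_\mu$, where $\mu$ runs over the finite set $\{\pm\om_j\pm\om_k\}$ and $F_\mu$ collects the monomials in $z,\bar z$ of frequency $\mu$. For $\mu>1$ we have $F_\mu=G_\mu(z)$. By \eqref{eqW} and \eqref{s1}, $\|\dot F_\mu+i\mu F_\mu\|_{L^2}+\|F_\mu\|_{L^\infty}\lesssim\CM^2$. Integrating by parts in $t$ and using Plancherel's theorem, we get
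\[
\|\widetilde F_\mu\|_{L^2(\R\setminus I_\mu)}\le C_\kappa\CM^2,\qquad I_\mu=[\mu-\kappa,\mu+\kappa].
\]
Given $\delta>0$, choose $\kappa$ so that the $I_\mu$ are disjoint and, for $\mu>1$, $I_\mu\subset(1,3)$ and $|\Gamma_\tau(F)-\Gamma_\mu(F)|\le\delta|F|^2$ on $I_\mu$. Since $\Gamma_\tau(F+F')\ge\frac12\Gamma_\tau(F)-\Gamma_\tau(F')$, the left side of \eqref{s2.1} is at least
\[
\frac12\sum_{\mu>1}\int_\R\Gamma_\mu(\widetilde F_\mu(\tau))\,d\tau-C\delta\|z\|_{L^4}^4-C_\kappa\CM^4 .
\]
The first term equals $\pi\sum_{\mu>1}\int_0^T\Gamma_\mu(G_\mu(z))\,dt$. By (H3) and homogeneity it is $\gtrsim\|z\|_{L^4}^4$. Taking $\delta$ small proves \eqref{s2}.

Together with Lemma \ref{lem.N} and \eqref{s1}, this yields
\begin{equation}\label{s2.2}
\sum_{|\al|\le N}\|\jD^{-1}Z^\al P_c\CN(U)\|_{X'}+\sum_{|\al|\le N-1}\|Z^\al P_c\CN(U)\|_{X'}\lesssim\eps_1 .
\end{equation}

\medskip\noindent{\it Step 3.} For every $\delta>0$,
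\begin{equation}\label{s3}
\CX_-\le\delta\CX+C_\delta\eps_1 .
\end{equation}
Indeed, \eqref{hi}, \eqref{lo} and \eqref{s2.2} give $\|W\|_{L^2L^2_{-2}}\le C\eta\CX+C_\eta\eps_1$. Let $0<\kappa\le1$ and $|\al|\le N$. The $X$ norm of $\jD^{-1}(1-\chi(\kappa D))Z^\al W$ is at most $C\kappa\CX$. To $\jD^{-1}\chi(\kappa D)Z^\al W$ we apply \eqref{flatX}, noting that $\jD^{-1}\chi(\kappa D)Z^\al(L-L_0)$ is localized of order $0$. Therefore
\[
\CX_-\le C\kappa\CX+C_\kappa\big(\eps_1+\|W\|_{L^2L^2_{-2}}\big).
\]
Choose first $\kappa$ and then $\eta$.

\medskip\noindent{\it Step 4.} We claim that
\begin{equation}\label{s4}
\CX\lesssim\eps_1+\CX_- .
\end{equation}
The frequencies $\la<1$ are controlled by $\CX_-$. So we must bound in $X_1$ the fields
\[
V=[\si,v,\ee,b]=P_1Z^\al W,\qquad|\al|\le N.
\]
Call a function \emph{negligible} if its $X_1'$ norm is $\lesssim\eps_1+\CX_-$. The following are negligible: $P_1$ of a term of type I--IV; the term $P_1Z^\al P_d\CN(U)$; a localized operator of order $-1$ applied to $Z^\be W$ with $|\be|\le N$; and an operator of Lemma \ref{lem.com} applied to a function of size $O(\CM)$ in $X_1$. Let $\CR=(1-\chi(4D))|D|^{-1}$. It has order $-1$ and equals $|D|^{-1}$ on the spectrum of $V$.

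\smallskip\noindent{\it The electromagnetic part.} The field $\Pi_2V$ solves $\pa_t\Pi_2V=L_0\Pi_2V+F$ with
\[
F=[0,0,\CR^2\na\times\na\times P_1Z^\al((n_*-1)u_c+\rho u),0]-\Pi_2P_1Z^\al P_d\CN(U).
\]
Since $\na\times((n_*-1)u_c)=(n_*-1)B_c+\na n_*\times u_c$, the linear term consists of localized operators of order $-1$ applied to the $Z^\be W$. Hence $F$ is negligible, and \eqref{flatX} gives $\|\Pi_2V\|_{X_1}\lesssim\eps_1+\CX_-$.

\smallskip\noindent{\it Reduction of the acoustic part.} Write $f\equiv0$ if $f$ is the sum of a negligible function and of localized operators of order $0$ applied to $Z^\be\rho_c,Z^\be u_c$ with $|\be|\le N$. A smooth function of $n$ is the sum of a constant, a time-independent Schwartz function and a small coefficient. Multiplication by such a function preserves the relation $f\equiv0$, and so do operators of order $0$. With $D_t=\pa_t+u\cdot\na$, we have
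\begin{equation}\label{s4.1}
D_t\si+n\na\cdot v\equiv0,\qquad D_tv+h'(n)\na\si+\ee\equiv0 .
\end{equation}
To see this, apply $Z^\al$ to the first two components of \eqref{eqW}. The terms in which $|\al|+1$ spatial fields fall on one factor $W$ are
\[
n\na\cdot Z^\al u_c+u\cdot\na Z^\al\rho_c,\qquad h'(n)\na Z^\al\rho_c+\sum_ku_k\na(Z^\al u_c)_k .
\]
The last sum equals $u\cdot\na Z^\al u_c+u\times Z^\al B_c$. The term $u\times Z^\al B_c$ and the other nonlinear terms are of types I--IV, because $(N+1)/2\le N-8$. The other terms from $L-L_0$ are Schwartz functions times $Z^\be\rho_c$ or $Z^\be u_c$. Finally, apply $P_1$ and commute it with the coefficients. The Schwartz parts give localized operators of order $0$. A small coefficient $g$ gives $[P_1,g]\jD(\jD^{-1}\na Z^\al W)$, which is negligible by \eqref{emb}. This proves \eqref{s4.1}.

Write $\La=\La_1$ and put
\[
y=\CR\na\cdot v,\qquad\theta=\La\CR\si+k(n)\si,\qquad k(n)=\frac{c(n)}n-c_0 .
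\]
On the spectrum of $V$, the multipliers $\La\CR-c_0$ and $\La-c_0|D|$ have order $-1$. Moreover $\na\cdot v=|D|y$, $\na\cdot\ee=-\si$, $k(1)=0$ and $D_tk(n)=-nk'(n)\na\cdot u$. By \eqref{s4.1} and Lemma \ref{lem.com},
\begin{align*}
D_t\theta&\equiv-\La y-\big(c_0(n-1)+nk(n)\big)|D|y\equiv-\frac{c(n)}{c_0}\La y,\\
D_ty&\equiv\La^2\CR\si+\big(h'(n)-c_0^2\big)|D|\si\equiv\frac{c(n)}{c_0}\La\theta .
\end{align*}
In the last step we used $h'-c_0^2=c_0(c-c_0)+ck$. Thus $w_\al=\theta-iy$ satisfies $(\pa_t+i\CA+\CT)w_\al\equiv0$, where
\[
\CA=\Op(a)=\frac{c_*}{c_0}\La,\qquad\CT=u\cdot\na+i\,\frac{c(n)-c_*}{c_0}\La .
\]
Conversely,
\begin{equation}\label{s4.2}
\si=\frac n{c(n)}\big(\theta-(\La\CR-c_0)\si\big),\qquad v=-\CR\na y+\CR^2\na\times b,\qquad\mathbb Q\ee=\CR^2\na\si .
\end{equation}
These formulas, for all indices $\be$, express the localized terms through $w=(w_\be)_{|\be|\le N}$ and $\bar w$, up to negligible errors. Hence
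\[
(\pa_t+i\CA+\CT)w=Qw+Q'\bar w+G,
\]
where $Q,Q'$ are matrices of localized operators of order $0$ and $G$ is negligible. Also $\|w\|_{X_1}\lesssim\CX$ and $\|\jD^{-1}w\|_{X_1}\lesssim\CX_-+\CM^2$.

We next remove $Q'\bar w$. The operator $S=\frac i2Q'\CA^{-1}$ is localized of order $-1$. The conjugate equation reads $\pa_t\bar w=i\CA\bar w+\cdots$, where $S$ applied to the omitted terms is negligible by Lemma \ref{lem.com}. So, up to negligible terms, $(\pa_t+i\CA+\CT)S\bar w$ equals $2iS\CA\bar w=-Q'\bar w$. Therefore $w'=w+S\bar w$ satisfies
\begin{equation}\label{s4.3}
(\pa_t+i\CA+\CT)w'=Qw'+G',\qquad G'\text{ negligible}.
\end{equation}

\smallskip\noindent{\it The weighted energy estimate.} The operator $Q$ is not small. To absorb it, take $m$ from Proposition \ref{p.esc}, a large constant $K$, and
\[
f=\Op(e^{-Km})w' .
\]
We use the calculus for the metric $dx^2/\jx^2+d\xi^2/\jxi^2$; see \cite[Sections 18.5--18.6]{Ho}. The commutator $i[\CA,\Op(e^{-Km})]$ equals $-K\Op(\{a,m\})\Op(e^{-Km})$ up to an operator with symbol of weight $\jx^{-2}\jxi^{-1}$. As $m$ is scalar, $[\Op(e^{-Km}),Q]$ is localized of order $-1$. The commutator with $\CT$ is covered by Lemma \ref{lem.com}. Thus \eqref{s4.3} gives
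\begin{equation}\label{s4.4}
\big(\pa_t+i\CA+\CT+K\Op(\{a,m\})\big)f=Qf+G'',\qquad\|G''\|_{X_1'}\le C_K(\eps_1+\CX_-).
\end{equation}

In this calculus, the sharp G\aa rding inequality \cite[Theorem 18.6.7]{Ho} states that a non-negative symbol $a'$ of weight $\jx^{-1}$ satisfies $\re\langle\Op(a')f,f\rangle\ge-C\|\jx^{-1}f\|_{H^{-1/2}}^2$. With Proposition \ref{p.esc} it yields
\[
\re\langle\Op(\{a,m\})f,f\rangle\ge\|f\|_{L^2_{-s_1}}^2-C\|f\|_{L^2_{-s_1}}\|\jD^{-1}f\|_{L^2_{-s_1}} .
\]
Take the real $L^2$ product of \eqref{s4.4} with $f$. The operators $Q$ and $\CA-\CA^*$ are localized of order $0$. They contribute at most $C_1\|f\|_{L^2_{-s_1}}^2$, with $C_1$ independent of $K$. The operator $\CT+\CT^*=-\na\cdot u+ic_0^{-1}[c(n)-c_*,\La]$ is covered by Lemma \ref{lem.com}. Fixing $K=C_1+1$ and integrating in time, we obtain
\[
\|f\|_{X_1}^2\lesssim\eps^2+\CX(\eps_1+\CX_-).
\]
Since $\Op(e^{Km})\Op(e^{-Km})-I$ has order $-1$, we have $\|w\|_{X_1}\lesssim\|f\|_{X_1}+\eps_1+\CX_-$. By \eqref{s4.2} the same bound holds for $\|\Pi_1V\|_{X_1}$. Altogether,
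\[
\CX\lesssim\eps_1+\CX_-+\CX^{1/2}(\eps_1+\CX_-)^{1/2},
\]
which proves \eqref{s4}.

\medskip\noindent{\it Step 5.} By \eqref{s3} and \eqref{s4}, $\CX\lesssim\eps_1$. For $|\al|\le N-8$, apply \eqref{flatY} to $Z^\al W$ with the source $Z^\al((L-L_0)W+P_c\CN(U))$. By \eqref{emb} and \eqref{s2.2}, $\CY\lesssim\eps_1+\CX\lesssim\eps_1$. Together with \eqref{s1} and \eqref{s2}, this proves the theorem.
\end{proof}

\subsection{Proof of global existence}

For $n>0$, \eqref{EM} is a symmetrizable hyperbolic system. By \cite{Ka2}, it has a unique local solution with $U\in C([0,T];H^N)$, which can be continued, together with any higher regularity of the data, as long as $\|U\|_{H^N}$ is bounded and $n$ is bounded below.

Let first $U(0)\in C_c^\infty$. Then $U(t)\in C_c^\infty$ by finite speed of propagation, $\CM$ is continuous in $T$, and $\CM\lesssim\eps$ at $T=0$. If $\delta_0$ is small, Theorem \ref{thm.ap} and the continuity argument show that the solution is global and that
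\begin{equation}\label{Mb}
\CM\lesssim\eps\qquad\text{for all }T>0 .
\end{equation}
For general data, apply radial mollifiers and radial cutoffs to $u(0)$ and $\ee(0)$, and define $\rho(0)$ and $B(0)$ by compatibility. This gives $C_c^\infty$ data converging in $Z^N$. By the $L^2$ estimate for differences, the corresponding solutions converge in $C([0,T];L^2)$ for each $T$. The limit is a global solution, and \eqref{Mb} holds for it by lower semicontinuity. This proves existence, uniqueness and \eqref{t.1}.

\section{Linearized system}\label{sec.lin}

\subsection{Space-time estimates in the uniform background}

Here we prove Proposition \ref{p.0}. On compatible fields,
\[
e^{tL_0}=\sum_{j,\pm}e^{\pm it\La_j}\Pi_{j,\pm},\qquad\Pi_{j,\pm}=\tfrac12(1\mp i\La_j^{-1}L_0)\Pi_j,
\]
and the $\Pi_{j,\pm}$ are Mikhlin multipliers. So it suffices to consider $e^{\pm it\La}$ with $\La=\La_j$. Let $\widetilde P_\la$ be a slightly wider cutoff with $\widetilde P_\la P_\la=P_\la$.

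\medskip\noindent{\it Proof of \eqref{flatX}.} Let $B_i=\la^{1-s_i}\jx^{-s_i}\widetilde P_\la$. We claim that
\begin{equation}\label{res0}
\|B_i(\La-\tau)^{-1}B_k^*\|_{L^2\to L^2}\lesssim1\qquad(\tau\notin\R,\ i,k\in\{1,2\}).
\end{equation}
By Hardy's inequality, $\|B_i\|_{L^2\to L^2}\lesssim\la$. This proves \eqref{res0} if $\tau$ has distance at least $\delta\la^2$ from the values of $\La(\xi)$ on the support of the symbol of $\widetilde P_\la$, for a fixed small $\delta$.

For the other $\tau$, write $(\La-\tau)^{-1}=(\La+\tau)(\La^2-\tau^2)^{-1}$. Agmon's estimate \cite{Ag,JK} states that for $s>1/2$, the operators $|\zeta|^{1/2}(-\De-\zeta)^{-1}$ and $\na(-\De-\zeta)^{-1}$ are bounded from $L^2_s$ to $L^2_{-s}$, uniformly for $\zeta\notin[0,\infty)$ with $|\zeta|$ bounded below. If $\la=1$, then $|\tau^2-1|\gtrsim1$ and \eqref{res0} follows. If $\la<1$, then $|\tau^2-1|\sim\la^2$. We replace $\jx^{-s_i}$ by the larger weight $|x|^{-s_i}$ and rescale to frequency one. There the singularity of the weight is harmless by Bernstein's inequality, because $s_i<3/2$, and Agmon's estimate applies again.

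By Kato's theorem \cite{Ka1}, \eqref{res0} implies that $B_ie^{\pm it\La}$ maps $L^2$ to $L^2L^2$, and that $F\mapsto\int_0^tB_ie^{\pm i(t-t')\La}B_k^*F(t')\,dt'$ is bounded on $L^2L^2$, uniformly in $\la$. Duality and Minkowski's inequality now give
\begin{equation}\label{Xla}
\|P_\la V\|_{X_\la}\lesssim\|P_\la V(0)\|+\|P_\la F\|_{X'_\la}.
\end{equation}
The $L^\infty L^2$ bound for $V$ follows from unitarity for the free part and from summing \eqref{Xla} for the Duhamel part.

\medskip\noindent{\it Proof of \eqref{flatY}.} For $y\in\R$ and $\theta\in\mathbb S^2$, let
\[
\CK f(y,\theta)=\int_0^\infty e^{iyk}k\hat f(k\theta)\,dk,\qquad[f]_R=\Big\|\sup_{|y|\le R}|\CK f(y,\cdot)|\Big\|_{L^2(\mathbb S^2)} .
\]
Fourier inversion gives $f(x)=-i(2\pi)^{-3}\int_{\mathbb S^2}(\pa_y\CK f)(x\cdot\theta,\theta)\,d\theta$. In polar coordinates about the direction of $x$, with polar angle $\vartheta$,
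\[
|x|\sin\vartheta\,(\pa_y\CK f)(x\cdot\theta,\theta)=(\pa_\vartheta\CK f)(x\cdot\theta,\theta)-\frac d{d\vartheta}\big(\CK f(x\cdot\theta,\theta)\big).
\]
Integrating this identity and using $H^3(\mathbb S^2)\subset C^1(\mathbb S^2)$, we get
\begin{equation}\label{ptw}
\sup_{|x|\le R}|x||f(x)|\lesssim\sum_{|\be|\le3}[\Omega^\be f]_R .
\end{equation}

We next show that for $R\ge1/\la$,
\begin{equation}\label{1d}
\big\|[e^{\pm it\La}\widetilde P_\la\jD^{-2}f]_R\big\|_{L^3_t}\lesssim(R/\la)^{1/12}\|f\| .
\end{equation}
By Minkowski's inequality and Plancherel's theorem it suffices to prove the one-dimensional estimate for fixed $\theta$. Consider a smooth dyadic piece $k\sim\mu$, where $\mu=\la$ if $\la<1$, and $\mu\gtrsim1$ if $\la=1$. On it, $\La'(k)\sim\la$ and $\La''(k)\sim\langle\mu\rangle^{-3}$. The kernel in the $TT^*$ argument is $\int e^{i(yk\pm t\La(k))}\psi(k/\mu)\,dk$, with $\psi\in C_c^\infty(0,\infty)$ and $|y|\le2R$. By van der Corput's lemma it is $O(\langle\mu\rangle^{3/2}|t|^{-1/2})$ for all $t$, and $O((\la|t|)^{-1})$ for $|t|\ge CR/\la$. Hence its supremum in $y$ has $L^{3/2}_t$ norm $\lesssim\langle\mu\rangle^{3/2}(R/\la)^{1/6}$. Young's inequality $L^{3/2}*L^{3/2}\subset L^3$ gives the bound $\langle\mu\rangle^{3/4}(R/\la)^{1/12}$ for this piece. The factor $\jD^{-2}$ allows us to sum in $\mu$, which proves \eqref{1d}.

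By \eqref{1d} and the dual of the smoothing estimate, the map
\[
F\mapsto\int_0^Te^{\pm i(t-t')\La}\widetilde P_\la^2\jD^{-2}F(t')\,dt'
\]
has norm $\lesssim\la^{s_i-1}(R/\la)^{1/12}$ from $L^2L^2_{s_i}$ to $L^3_t$ with values in $[\,\cdot\,]_R$. The Christ-Kiselev lemma \cite{CK} states that such a bound persists when the integral is restricted to $t'<t$, provided that the time exponent of the source is smaller than that of the target. Here these are $2$ and $3$. Sources in $L^1L^2$ are handled by Minkowski's inequality.

Let $I$ denote the right side of \eqref{flatY}. We apply these bounds to each $(1-\De)\Omega^\be P_\la V$ with $|\be|\le3$. Then \eqref{ptw} gives
\[
\|P_\la V\|_{L^3L^\infty(R/2\le|x|\le R)}\lesssim\la^{5/6}(\la R)^{-11/12}I\qquad(R\ge1/\la).
\]
For $|x|\le1/\la$ and $s=2s_1/3$, the Bernstein and Sobolev inequalities give $|P_\la V|\lesssim\la^{3/2-s}\|P_\la V\|_{H^2_{-s}}$. By \eqref{Xla} and H\"older's inequality, the $L^3_t$ norm of this is $\lesssim\la^{3/2-s-2(1-s_1)/3}I=\la^{5/6}I$. Since $7/8<11/12$, summation over dyadic $R$ proves \eqref{flatY}. \qed

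\subsection{Spectrum and local decay in the non-uniform background}

Here we prove Proposition \ref{p.L}. For compatible $V=[\si,v,\ee,b]$, the quantities $\na\si$, $\na\cdot v$, $\na\times\ee$, $\na\times b$ are determined by $LV$ and $V$, while $\na\times v=b$, $\na\cdot\ee=-\si$ and $\na\cdot b=0$. The local div-curl estimate therefore gives
\begin{equation}\label{ell}
\|V\|_{H^{k+1}_s}\lesssim\|LV\|_{H^k_s}+\|V\|_{H^k_s}.
\end{equation}
On compatible fields, for $\re\zeta>0$,
\[
R_0(\zeta):=(\zeta-L_0)^{-1}=(\zeta+L_0)\sum_j(\La_j^2+\zeta^2)^{-1}\Pi_j .
\]
For $s>1$, convolution with $e^{-\kappa|x|}/|x|$ is norm-continuous in $\kappa$, $\re\kappa\ge0$, as a map from $L^2_s$ to $H^2_{-s}$; see \cite{JK}. So $R_0(\zeta):L^2_{5/4}\to H^1_{-5/4}$ extends norm-continuously to $\re\zeta\ge0$.

\begin{lemma}\label{lem.un}
Let $\tau\in\R$, and let $V\in H^1_{-2}$ satisfy $V=R_0(-i\tau)(L-L_0)V$. If $|\tau|<1$, then $V\in\CS$. If $|\tau|>1$, or if $|\tau|=1$ and {\rm(H2)} holds, then $V=0$.
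\end{lemma}

\begin{proof}
The field $V$ is compatible and $LV=-i\tau V$. By \eqref{ell}, $V\in H^k_{-2}$ for all $k$, so $(L-L_0)V\in\CS$. If $|\tau|<1$, the symbol of $R_0(-i\tau)$ is smooth, because $(\La_2^2-\La_1^2)\Pi_1$ is a differential operator. Hence $V\in\CS$. If $|\tau|=1$, the kernels of $(\La_j^2-1)^{-1}\Pi_j$ are homogeneous of degree $-1$, so $V$ has the decay required in (H2).

Let $|\tau|>1$. By conjugation we may take $\tau>1$. With $d=h'(n_*)\si$, the equation $LV=-i\tau V$ gives
\begin{gather}
(\tau^2-n_*)v=\na\times b-i\tau\na d,\qquad(\tau^2-n_*)\ee=i\tau\na\times b+n_*\na d,\label{alg}\\
\De d+\frac{\tau^2-n_*}{c_*^2}d=-i\tau\,v\cdot\na\log n_*,\qquad\De b+(\tau^2-n_*)b=\na n_*\times v .\label{helm}
\end{gather}
Put $k_2=\sqrt{\tau^2-1}$, $k_1=k_2/c_0$ and $x=r\theta$ with $r=|x|$. By the formula for $R_0$, $\si$ and $b$ are the convolutions of $e^{ik_1r}/r$ and $e^{ik_2r}/r$ with Schwartz functions $g_1$ and $g_2$. Thus, up to errors $O(r^{-2})$,
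\[
d=c_0^2\hat g_1(k_1\theta)\frac{e^{ik_1r}}r,\quad b=\hat g_2(k_2\theta)\frac{e^{ik_2r}}r,\quad\na d=ik_1\theta d,\quad\na\times b=ik_2\theta\times b,\quad\theta\cdot b=0 .
\]
The energy flux $\re(n_*d\,\bar v+\ee\times\bar b)$ is divergence free. By \eqref{alg} its radial component is
\[
\frac\tau{\tau^2-1}\big(k_1|d|^2+k_2|b|^2\big)+O(r^{-3}).
\]
Integrating over large spheres, we find that $\hat g_j=0$ on $|\xi|=k_j$. Hence $d,b\in\CS$.

We now use a Carleman estimate of the classical kind; compare \cite[Section 14.7]{Ho}. For $k>0$, $M\ge0$ and $\phi\in\CS$ supported in $r\ge1$,
\begin{equation}\label{carl}
\|r^M\phi\|+\|r^M\na\phi\|\le C_k\|r^{M+2}(\De+k^2)\phi\| .
\end{equation}
To prove it, put $r=e^t$, $\mu=M+1$ and $\psi=r^{\mu+1/2}\phi$. Then
\[
r^{\mu+5/2}(\De+k^2)\phi=(S-2\mu\pa_t)\psi,\qquad S=\pa_t^2+\De_\theta+\mu^2-\tfrac14+k^2e^{2t}.
\]
In $L^2(dt\,d\theta)$, an integration by parts gives
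\[
\|(S-2\mu\pa_t)\psi\|^2=\|S\psi\|^2+4\mu^2\|\pa_t\psi\|^2+4\mu k^2\|e^t\psi\|^2 .
\]
This controls $\|\psi\|$ and $\|\pa_t\psi\|$. By Hardy's inequality on $t>0$ it also controls $\mu\|e^{-t}\psi\|$. Pairing $S\psi$ with $e^{-2t}\psi$ then controls $\|e^{-t}\na_\theta\psi\|$, and \eqref{carl} follows.

By \eqref{alg} and \eqref{helm}, for large $r$,
\[
|(\De+k_1^2)d|+|(\De+k_2^2)b|\lesssim r^{-3}\big(|d|+|\na d|+|b|+|\na b|\big).
\]
Apply \eqref{carl} to $(1-\chi(x/R))d$ and $(1-\chi(x/R))b$. For $R$ large, independent of $M$, the terms just displayed are absorbed, and the cutoff errors are $O((2R)^M)$. Letting $M\to\infty$, we see that $d$ and $b$, and hence $V$, vanish for $r>2R$.

Finally, $\De v=\na\big((i\tau\si-v\cdot\na n_*)/n_*\big)-\na\times b$. With \eqref{helm}, this shows that $\Psi=[d,b,v]$ satisfies $|\De\Psi|\lesssim|\Psi|+|\na\Psi|$. A solution of such an inequality which vanishes on an open set vanishes identically \cite{Ar}. So $\Psi=0$, and then $\ee=i\tau v-\na d=0$.
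\end{proof}

\noindent{\bf Proof of Proposition \ref{p.L}:} We use the following compactness property. Let $\zeta_k\to\zeta$ with $\re\zeta_k\ge0$, let $F_k\to F$ in $\CH\cap L^2_2$, and let
\begin{equation}\label{LS}
V_k=R_0(\zeta_k)\big(F_k+(L-L_0)V_k\big),\qquad\|V_k\|_{L^2_{-2}}\lesssim1 .
\end{equation}
Then $V_k$ is bounded in $H^1_{-2}$ by \eqref{ell}, and so in $H^1_{-5/4}$ by \eqref{LS}. Hence a subsequence converges in $L^2_{-2}$ to a solution of the limiting equation.

Trapped modes satisfy the equation of Lemma \ref{lem.un}, so they lie in $\CS$. If $LV=0$ in $\CH$, then $\ee-\na(h'(n_*)\na\cdot\ee)=0$ and $n_*v+\na\times\na\times v=0$, whence $V=0$. Suppose that there are infinitely many orthogonal trapped modes $V_k$, normalized in $L^2_{-2}$. A subsequence has a nonzero limit, whose frequency lies in $(-1,1)$ by Lemma \ref{lem.un}. Then $R_0(\zeta_k)$ is uniformly bounded on $L^2$, so $V_k$ is bounded in $\CH$. By orthogonality it tends weakly to zero, a contradiction.

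Next, for every $K$,
\begin{equation}\label{LAP}
\|(\zeta-L)^{-1}P_cF\|_{L^2_{-2}}\le C_K\|F\|_{L^2_2}\qquad(0<\re\zeta\le1,\ |\im\zeta|\le K).
\end{equation}
Otherwise there is a sequence as in \eqref{LS} with $F_k\to0$, $\|V_k\|_{L^2_{-2}}=1$, $P_dV_k=0$, and necessarily $\re\zeta_k\to0$. By Lemma \ref{lem.un}, its limit is a trapped mode annihilated by $P_d$, which is impossible. For the same reason, the limiting equation of \eqref{LS} has at most one solution with $P_dV=0$. Together with \eqref{LAP} and compactness, this gives the continuous extension to $\re\zeta=0$.

Since $[L,\jx^s]$ is a multiplication operator of size $O(\jx^{s-1})$, the energy estimate and duality show that $e^{tL}$ has norm $O(\langle t\rangle^2)$ on $L^2_{\pm2}$. We have $\chi_\eta=\int k(t)e^{\eta tL}dt$ with $k\in\CS(\R)$ and $\int k=1$. So $\chi_\eta$ is bounded on $L^2_{\pm2}$, and \eqref{hi} follows from $e^{\eta tL}V-V=\int_0^{\eta t}e^{t'L}LV\,dt'$.

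To prove \eqref{lo}, let $\pa_tV_1=L_0V_1+F$ with $V_1(0)=V_0$, and put $G=(L-L_0)V_1$. By \eqref{flatX}, the right side of \eqref{lo} bounds $V_1$ in $L^\infty L^2\cap L^2H^1_{-2}$, and hence $G$ in $L^2L^2_2$. The field $V_2=V-P_cV_1$ solves $\pa_tV_2=LV_2+P_cG$ with zero data. The operator $\chi_\eta(\zeta-L)^{-1}P_c:L^2_2\to L^2_{-2}$ is uniformly bounded for $0<\re\zeta\le1$: use \eqref{LAP} for $|\im\zeta|\le3/\eta$, and the spectral theorem otherwise. The Laplace transform and Plancherel's theorem give $\|\chi_\eta V_2\|_{L^2L^2_{-2}}\le C_\eta\|G\|_{L^2L^2_2}$. The $L^\infty L^2$ bound then follows from $\frac d{dt}(\chi_\eta V_2,\chi_\eta V_2)_*=2\re(\chi_\eta P_cG,\chi_\eta V_2)_*$. \qed

\subsection{Escape function}

Here we prove Proposition \ref{p.esc}, a variant of a lemma of Doi \cite{Doi}. Let $H$ be the Hamilton field of $c_*|\xi|$ and let $\phi_0=x\cdot\xi/|\xi|$. Then $H\phi_0=c_*+O(|x||\na c_*|)$ and $H|x|=c_*\phi_0/|x|$. In particular $H\phi_0\ge c_0/2$ outside a ball. A ray which is outside that ball with $\phi_0>0$ keeps moving outwards. By (H1) and compactness, all rays starting in a given ball leave it for good within a uniform time.

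Take $0\le\psi\in C_c^\infty(\R^3)$ with $H\phi_0+\psi\ge c_0/2$. Its integral along the forward ray, $I(x,\xi)=\int_0^\infty\psi(x(t))\,dt$, is smooth, bounded and homogeneous of degree $0$ in $\xi$, and $HI=-\psi$. For $R_1$ large, $\phi=\phi_0-\chi(x/R_1)I$ therefore satisfies $H\phi\ge c_0/4$. Choose $R_2\ge2R_1$ so that $H\phi\ge c_*(1-\frac12\jx^{-2})$ for $|x|\ge R_2$. For $R\ge1$ put
\[
\varrho=(|x|^2+R^2)^{1/2},\qquad g(\varrho)=2-\varrho^{1-2s_1},\qquad f=g/\varrho,\qquad m_0=f(\varrho)\phi .
\]
Then $Hm_0=fH\phi+c_*f'\phi\phi_0/\varrho$. For $|x|\le R_2$ the second term is $O(f/R^2)$, so $Hm_0>0$ there once $R$ is large. For $|x|\ge R_2$ we have $\phi=\phi_0$. With $\vartheta=\phi_0^2/\varrho^2\le1-\jx^{-2}$, we get
\[
Hm_0\ge c_*\big(\tfrac12f(1-\vartheta)+g'\vartheta\big)\gtrsim\jx^{-2s_1}.
\]
Multiply $m_0$ by a constant so that $Hm_0\ge\jx^{-2s_1}$ everywhere, and set $m=(1-\chi(2\xi))m_0$. With $\kappa=c_0|\xi|/\La_1(\xi)=1+O(\jxi^{-2})$, a direct computation gives
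\[
\{a,m\}=(1-\chi(2\xi))\,\kappa\,Hm_0+O(|\na c_*|\jxi^{-2}).
\]
This proves the proposition. \qed

\subsection{Verification of the hypotheses}

Here we prove Proposition \ref{p.ver}. Along a ray $|\xi|$ stays between two positive constants, and $\frac d{dt}(x\cdot\xi)=(c_*-x\cdot\na c_*)|\xi|$. So (H1) follows from the first of the two conditions
\begin{equation}\label{suff}
\inf(c_*-x\cdot\na c_*)>0,\qquad n_*\ge1-\kappa\jx^{-2},\quad\text{where }\kappa=\tfrac19\min\{1,\inf h'(n_*)\}.
\end{equation}

Both conditions hold in each case. In (a), $c_*$ is constant and $n_*\ge1$ by Lemma \ref{lem.st}. In (b), $n_*\ge1$ again, and $n_*$ is radial by uniqueness. In the notation of Lemma \ref{lem.st}, $(-\De+g'(\phi))\pa_1\phi=\pa_1\nb\le0$ in $\{x_1>0\}$, and $\pa_1\phi$ vanishes on the boundary and at infinity. By the maximum principle $n_*$ is radially non-increasing, so $x\cdot\na c_*\le0$. In (c), \eqref{phi} and interior estimates show that $\jx^2(|n_*-1|+|\na n_*|)$ is uniformly small.

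Now let $LV=-i\tau V$ with $0<|\tau|\le1$, where $V$ is as in (H2) or is a trapped mode. In the latter case $V\in\CS$ by Lemma \ref{lem.un}; the value $\tau=0$ was excluded above without the use of (H2). The field $w=-i\tau\ee$ satisfies
\[
n_*v+\na\times\na\times v=w,\qquad w-\na(h'(n_*)\na\cdot w)=\tau^2v .
\]
In particular $w-v\in L^2$. Multiply these equations by $\tau^2\bar v$ and $\bar w$, add, and integrate the real part over $|x|\le R$. The boundary terms are $O(1/R)$. Discarding the term $(1-\tau^2)|w|^2\ge0$ and using $\tau^2\le1$, we obtain
\begin{equation}\label{neg}
\int\big((n_*-1)|v|^2+|\na\times v|^2+h'(n_*)|\na\cdot w|^2+|w-v|^2\big)dx\le0 .
\end{equation}
The field $v+\mathbb Q(w-v)\in L^6+L^2$ has curl $\na\times v$ and divergence $\na\cdot w$. Hardy's inequality for it gives
\[
\|\jx^{-1}v\|^2\le8\|\na\times v\|^2+8\|\na\cdot w\|^2+2\|w-v\|^2 .
\]
By \eqref{suff} and \eqref{neg}, the three norms on the right vanish. Hence $v=w=0$ and $V=0$. \qed

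\section{Decay in time for the nonlinear system}\label{sec.dec}

It remains to prove \eqref{t.2}, \eqref{t.3} and \eqref{t.4}. By \eqref{Mb} and \eqref{emb},
\[
\int_0^\infty\|\jx^{3/4}W\|_{L^\infty}^3\,dt\lesssim\eps^3,\qquad\int_0^\infty|z|^4\,dt\lesssim\eps^2 .
\]
Since $\|W(t)\|_{L^\infty}\lesssim\eps$, this gives \eqref{t.4}. If there are no trapped modes, then $U=W$ and \eqref{t.2} holds. By \eqref{eqU} and \eqref{t.1}, $U$ is Lipschitz in time with values in $L^\infty$. So \eqref{t.4} implies $\|U(t)\|_{L^\infty}\to0$, and therefore $z(t)\to0$. Interpolation with the $L^2$ bound gives the decay in $L^q$ for $q>2$.

Finally, $\pa_tW=L_0W+F$ with $F=(L-L_0)W+P_c\CN(U)$. For $|\al|\le N-1$, the $X'$ norm of $\pa^\al F$ on $[T_1,T_2]$ tends to zero as $T_1\to\infty$, uniformly in $T_2$. Indeed, its estimate by \eqref{emb}, Lemma \ref{lem.N} and \eqref{s1} is a convergent sum, each term of which contains a norm that is finite on $[0,\infty)$ and has a finite time exponent. By \eqref{flatX} on $[T_1,T_2]$, $e^{-tL_0}W(t)$ is Cauchy in $H^{N-1}$ as $t\to\infty$. Let $U_+$ be its limit. Since $U_d(t)\to0$, \eqref{t.3} follows. This proves Theorem \ref{thm2}, and with it Theorem \ref{thm1}. \qed

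\end{document}
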